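# Weak domination by a Rademacher series implies strong domination

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve Oleszkiewicz's problem. If the one-dimensional marginals of a random vector $Y$ in a Banach space are dominated by those of a Rademacher series $X$, then $\mathbb E\|Y\|\le L\,\mathbb E\|X\|$ for a universal constant $L$. In fact $Y-\mathbb EY$ is dominated by $LX$ in convex order, and the signs may be replaced by any independent symmetric variables with log-concave tails. The main step shows that the supremum of a Bernoulli process is captured by chaining inside the convex hull of its index set. It follows that the Bednorz–Martynek comparison conjecture holds on convex sets. We disprove it for general sets and find the exact order of the loss.

## 1. Introduction

Throughout, $(\varepsilon_i)$ are independent random signs, $\|\cdot\|_p$ is the $L_p$ norm, and $L$ is a universal constant that may change from line to line. The following question of Oleszkiewicz was published by Latała [10].

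**Problem.** Let $X=\sum\varepsilon_iu_i$ and $Y=\sum\varepsilon_iv_i$ converge a.s. in a Banach space $F$. Suppose that
$$\mathbb P(|\varphi(Y)|\ge t)\le \mathbb P(|\varphi(X)|\ge t)\qquad(\varphi\in F^*,\ t>0).$$
Is $\mathbb E\|Y\|\le L\,\mathbb E\|X\|$?

### Previous results

For Gaussian $X$, the analogous statement follows from Talagrand's majorizing measure theorem [14]. Van Handel [6] recently strengthened it to a comparison in convex order. Latała [10] proved the comparison of norms for series in symmetric variables with log-concave tails satisfying a $\Delta_2$ condition, with a constant depending on that condition. See [11] for related results under regular moment growth. These hypotheses exclude random signs.

Latała remarked in [10], without proof, that the Bernoulli conjecture would give a positive answer. That conjecture was proved by Bednorz and Latała [3], but an obstacle remained. Their theorem splits the index set into an $\ell_1$ part and a Gaussian part. These parts need not lie in the subspace $\{(\varphi(u_i))_i:\varphi\in F^*\}$, and the hypothesis says nothing outside that subspace.

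The problem was therefore taken up again by Bednorz [2] and by Bednorz and Martynek [4], who obtained partial answers. They conjectured more generally [4, Conjecture 2] that comparison of all moments of the increments of two Bernoulli processes implies comparison of their expected suprema. They proved this in three cases:

- when the comparison extends to the sum of the two parts of the decomposition;
- when the Gaussian parts of the increments are comparable by themselves;
- when the index vectors have disjoint supports.

Recently, expected suprema for log-concave tails have been characterized without the $\Delta_2$ condition [8]; see also [5]. The functionals in [8] are built from coordinatewise costs, rather than from moments of increments.

### New results

A symmetric variable $\zeta$ has *log-concave tails* if $t\mapsto-\log\mathbb P(|\zeta|\ge t)$ is convex from $[0,\infty)$ to $[0,\infty]$. Signs, Gaussians and symmetric exponentials are examples. Let $\mathcal L$ be the class of finite or a.s. convergent series $\sum\zeta_iu_i$ in separable real Banach spaces, where the $\zeta_i$ are independent and symmetric with log-concave tails.

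Write $U\le_{cx}V$ if $\mathbb Ef(U)\le\mathbb Ef(V)$ for every continuous convex $f$.

**Theorem A.** *Let $X\in\mathcal L$ take values in $F$. Let $Y$ be any random vector in $F$ such that*
$$\|\varphi(Y)\|_p\le\|\varphi(X)\|_p\qquad(\varphi\in F^*,\ p\ge2).$$
*Then $Y-\mathbb EY\le_{cx}LX$. Moreover, for all $p\ge1$ and $t>0$,*
$$(\mathbb E\|Y\|^p)^{1/p}\le L(\mathbb E\|X\|^p)^{1/p},\qquad \mathbb P(\|Y\|>Lt)\le L\,\mathbb P(\|X\|>t).$$

This answers Oleszkiewicz's question, with no structural assumption on $Y$.

The proof rests on a geometric theorem. For a finite nonempty $T\subset\mathbb R^d$ and a random vector $X$ in $\mathbb R^d$, put $S_X(T)=\mathbb E\max_{t\in T}\langle t,X\rangle$. A *chain* is a sequence of maps $\pi_k:T\to\operatorname{conv}T$, $k\ge0$, such that $\pi_0$ is constant, $|\pi_k(T)|\le2^{2^k}$, and $\pi_k(t)=t$ for all large $k$. Its *length* is
$$\max_{t\in T}\sum_{k\ge1}\big\|\langle\pi_k(t)-\pi_{k-1}(t),X\rangle\big\|_{2^k}.$$
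Let $\Gamma_X(T)$ be the infimum of the lengths of all chains.

**Theorem B.** *For every $X\in\mathcal L$ in $\mathbb R^d$ and every finite nonempty $T\subset\mathbb R^d$,*
$$L^{-1}S_X(T)\le\Gamma_X(T)\le L\,S_X(T).$$

The next theorem shows that passing to the convex hull is essential.

**Theorem C.** *(a) Let $X\in\mathcal L$ take values in $\mathbb R^d$, let $D\subset\mathbb R^d$ be convex, and let $(Z_t)_{t\in D}$ be any process with*
$$\|Z_t-Z_s\|_p\le\|\langle t-s,X\rangle\|_p\qquad(s,t\in D,\ p\ge2).\tag{1}$$
*Then $\mathbb E\max_{s,t\in T}(Z_t-Z_s)\le L\,S_X(T)$ for every finite $T\subset D$.*

*(b) Let $X=\varepsilon$ be a vector of signs, and assume (1) only on $T$. For integers $r\ge2$, the best constant in (a), over all dimensions and all sets with $|T|\le2^{2^r}$, is of order $r/\log r$. The lower bound is attained by Bernoulli processes $Z_t=\langle\psi(t),\varepsilon\rangle$. In particular, Conjecture 2 of [4] is false.*

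### Method

Our starting point is the principle behind Astashkin's Theorem 2.1 in [1]. Comparison in distribution with Rademacher sums is equivalent to comparison of all moments, and these moments are given by the $K$-functional of the couple $(\ell_1,\ell_2)$.

We use both halves of this principle. The $K$-functional turns the problem into a deterministic one, which we solve by a minimax argument (Proposition 3). This is the main new ingredient. The passage from moments back to distributions (Lemma 2) makes the hypothesis of Theorem A stable under independent sums, and this yields convex order.

The original problem needs only Lemma 1, Section 3 and the first step of Section 5.

## 2. Preliminaries

For $a\in\mathbb R^n$, let $|a|_q$ be the $\ell_q$ norm and $|a|$ the vector of absolute values. Let $a1_J$ be $a$ with its coordinates outside $J$ set to zero. Let $\xi_i$ be independent mean-one exponential variables, independent of the signs, and put $\mathcal E=(\varepsilon_i\xi_i)_i$. For a map $y:T\to\mathbb R^n$, write $S_X(y)=S_X(y(T))$.

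The $K$-functional and its dual description are
$$K_p(a)=\inf_{a=b+c}\big(|b|_1+\sqrt p\,|c|_2\big)=\max\{\langle a,z\rangle:|z|_\infty\le1,\ |z|_2\le\sqrt p\}.$$
Hitczenko's theorem [7] and the inequalities of Khintchine and Bernstein give, for $p\ge2$,
$$L^{-1}K_p(a)\le\|\langle a,\varepsilon\rangle\|_p\le K_p(a),\qquad \|\langle a,\mathcal E\rangle\|_p\le L(\sqrt p\,|a|_2+p|a|_\infty).\tag{2}$$

An increasing sequence $(\mathcal B_k)_{k\ge0}$ of partitions of a finite set $T$ is *admissible* if $\mathcal B_0=\{T\}$ and $|\mathcal B_k|\le2^{2^k}$. The cell containing $t$ is $B_k(t)$. We always take $\mathcal B_k$ to consist of singletons once $k\ge1$ and $2^{2^k}\ge|T|$.

We use three further published theorems.

**(BL)** (Bednorz–Latała [3].) For finite $T\subset\mathbb R^n$ there are a decomposition $t=x(t)+y(t)$ and an admissible sequence such that, for all $t\in T$,
$$|x(t)|_1+\sum_{k\ge0}2^{k/2}\operatorname{diam}_2y(B_k(t))\le L\,S_\varepsilon(T).$$

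**(T)** (Talagrand [15].) For a finite set $T$ and a map $y:T\to\mathbb R^n$ there is an admissible sequence such that, for all $t\in T$,
$$\sum_{k\ge0}\Big(2^{k/2}\operatorname{diam}_2y(B_k(t))+2^k\operatorname{diam}_\infty y(B_k(t))\Big)\le L\,S_{\mathcal E}(y).$$
This is the bound $\gamma_2(\cdot,\ell_2)+\gamma_1(\cdot,\ell_\infty)\le LS_{\mathcal E}$, with the two partition sequences merged.

**(M)** (A consequence of Latała [9, Theorem 1].) For $X\in\mathcal L$ and $p\ge1$,
$$(\mathbb E\|X\|^{2p})^{1/(2p)}\le L(\mathbb E\|X\|^p)^{1/p}<\infty.$$
By the Paley–Zygmund inequality, the series defining $X$ therefore converges in every $L_p$.

The following union bound is standard.

**Lemma 1.** *Let $D_k(t)$, for $k\ge1$ and $t\in T$, be random variables, with at most $4^{2^k}$ distinct ones for each $k$. Then*
$$\mathbb E\max_t\sum_k|D_k(t)|\le12\max_t\sum_k\|D_k(t)\|_{2^k}.$$

*Proof.* Let $R=\sup_{k,t}|D_k(t)|/\|D_k(t)\|_{2^k}$, with $0/0=0$. For $u\ge8$, Markov's inequality gives $\mathbb P(R>u)\le\sum_{k\ge1}(4/u)^{2^k}\le32u^{-2}$. Hence $\mathbb ER\le12$. ∎

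Take $D_k(t)=Z_{\pi_k(t)}-Z_{\pi_{k-1}(t)}$. If (1) holds on $\operatorname{conv}T$, we obtain
$$\mathbb E\max_{s,t\in T}(Z_t-Z_s)\le24\,\Gamma_X(T).\tag{3}$$
This proves the lower bound in Theorem B and reduces Theorem C(a) to the upper bound.

The first part of the next lemma is a one-sided form of the argument in [1, Theorem 2.1]. For the second part, compare [5, Lemma 8.1].

**Lemma 2.** *Let $U,V$ be real random variables and $\alpha\ge1$. Suppose that $\|U\|_p\le\|V\|_p<\infty$ and $\|V\|_{2p}\le\alpha\|V\|_p$ for all $p\ge1$. Then*
$$\mathbb P(|U|>Ct)\le C\,\mathbb P(|V|>t)\qquad(t>0),$$
*where $C=C(\alpha)\ge2$. If also $\mathbb EU=0$ and $V$ is symmetric, then $U\le_{cx}2C^2V$.*

*Proof.* We may assume $V\ne0$. Put $\beta=2\log(2\alpha)>1$. The Paley–Zygmund and Markov inequalities give
$$\mathbb P(|V|>\tfrac12\|V\|_p)\ge(1-2^{-p})^2\alpha^{-2p}\ge e^{-\beta p}\ge\mathbb P(|U|>e\|V\|_{\beta p}).$$
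Also $\|V\|_{\beta p}\le\alpha^{\lceil\log_2\beta\rceil}\|V\|_p$. Since $p\mapsto\|V\|_p$ is continuous, this proves the tail bound for $\frac12\|V\|_1\le t<\frac12\|V\|_\infty$. For smaller $t$ we have $\mathbb P(|V|>t)\ge e^{-\beta}$. For larger $t$ we have $|U|\le2t$ a.s.

For the second claim, apply the tail bound to $\tilde U=(U-U')/2$, where $U'$ is an independent copy of $U$. Let $\delta$ be an independent $\{0,1\}$-valued variable with mean $1/C$. Then $|\delta\tilde U/C|$ is stochastically dominated by $|V|$. Both $\delta\tilde U$ and $V$ are symmetric, and $f(s)+f(-s)$ is nondecreasing in $s\ge0$ for convex $f$. Hence $\delta\tilde U/C\le_{cx}V$. Finally, $U/(2C^2)=\mathbb E[\delta\tilde U/C\mid U]$, so Jensen's inequality finishes the proof. ∎

## 3. Chaining inside the convex hull

We approximate $t=x(t)+y(t)$ by barycenters of smaller and smaller subsets of $T$. For the Gaussian part $y$, any choice of barycenters works. For the $\ell_1$ part $x$, a careless choice can cost a constant at every level. The next proposition chooses them so that the total cost is bounded.

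**Proposition 3.** *Let $T$ be a finite set, $(\mathcal B_k)$ an admissible sequence, and $x:T\to\mathbb R^n$ a map with $|x(t)|_1\le1$. There are increasing partitions $\mathcal A_k$ refining $\mathcal B_k$, with $\mathcal A_0=\{T\}$ and $|\mathcal A_k|\le2^{2^{k+7}}$, and probability measures $\mu_{k,A}$ on the cells $A\in\mathcal A_k$, such that the barycenters $x_k(t)=\int x\,d\mu_{k,A_k(t)}$ satisfy*
$$\sum_{k\ge1}K_{2^k}\big(x_k(t)-x_{k-1}(t)\big)\le30\qquad(t\in T).$$

At each level, a dual vector for the $K$-functional will charge the cost of that level to the coordinates. Once a coordinate has received total charge 1, we stop charging it and start recording its value in the partition.

*Proof.* Along with $\mathcal A_k$ we construct vectors $z_k(t)\in[0,1]^n$ that depend only on $A_k(t)$ and satisfy $|z_k(t)|_2\le2^{k/2}$. Put
$$J_k(t)=\Big\{i:\sum_{j<k}z_j(t)_i\ge1\Big\},\qquad I_k(t)=J_k(t)\setminus J_{k-1}(t)\quad(k\ge1).$$
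Thus $J_0(t)=\emptyset$. For $k\ge1$, the sets $I_1(t),\dots,I_k(t)$ partition $J_k(t)$ and depend only on $A_{k-1}(t)$. Moreover,
$$|J_k(t)|\le\Big|\sum_{j<k}z_j(t)\Big|_2^2\le\Big(\sum_{j<k}2^{j/2}\Big)^2\le6\cdot2^k.\tag{4}$$

*The partition at level $k\ge1$.* Fix a cell of $\mathcal A_{k-1}$. On it the sets $I_1,\dots,I_k$ are fixed. For $1\le j\le k$, let $r_j(t)$ be the least element of $\{2^{-j},2^{-j+1},\dots,1\}$ that is at least $|x(t)1_{I_j}|_1$. Split the cell according to $B_k(t)$ and the values $r_1(t),\dots,r_k(t)$.

The unit ball of an $N$-dimensional normed space can be covered by $(1+2/\delta)^N$ balls of radius $\delta$. Take $\delta=2^{j-k}$ and use (4). For each $j\le k$, we can then split every piece into at most $2^{6\cdot2^j(k-j+2)}$ parts, on each of which
$$|(x(s)-x(t))1_{I_j}|_1\le2^{j-k+1}r_j(t).\tag{5}$$
This defines $\mathcal A_k$. We have
$$\log_2\frac{|\mathcal A_k|}{|\mathcal A_{k-1}|}\le2^k+\sum_{j=1}^k\log_2(j+1)+6\sum_{j=1}^k2^j(k-j+2)\le38\cdot2^k.$$
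Hence $\log_2|\mathcal A_k|\le76\cdot2^k\le2^{k+7}$.

*The measures and the vectors $z_k$, for $k\ge0$.* Fix $A\in\mathcal A_k$, and let
$$Q_A=\{z\in[0,1]^n:\ z=0\text{ on }J_k,\ |z|_2\le2^{k/2}\}.$$
Apply von Neumann's minimax theorem to the bilinear function $(\mu,z)\mapsto\int\langle|x(s)|,z\rangle\,d\mu(s)$, where $\mu$ is a probability measure on $A$ and $z\in Q_A$. It gives $\mu_{k,A}$ and $z_A\in Q_A$ such that
$$\max_{z\in Q_A}\int\langle|x(s)|,z\rangle\,d\mu_{k,A}(s)=\min_{t\in A}\langle|x(t)|,z_A\rangle.\tag{6}$$
Set $z_k(t)=z_A$ for $t\in A$. This completes the construction.

*The estimate.* Fix $t$ and drop it from the notation. Write
$$x_k=x1_{J_k}+e_k+w_k,\qquad e_k=(x_k-x)1_{J_k},\quad w_k=x_k1_{J_k^c}.$$
By the dual formula for $K_p$ and (6),
$$K_{2^k}(w_k)=\max_{z\in Q_{A_k(t)}}\langle|x_k|,z\rangle\le\langle|x|,z_k\rangle.$$
Each coordinate of $\sum_kz_k$ is at most 2. Indeed, its summands are at most 1, and they vanish once the partial sum has reached 1. Therefore
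$$\sum_{k\ge0}K_{2^k}(w_k)\le2.\tag{7}$$

The sets $I_j$ are disjoint and $r_j\le2^{-j}+2|x1_{I_j}|_1$, so $\sum_{j\ge1}r_j\le3$. Averaging (5) over $s$ gives
$$\sum_{k\ge0}|e_k|_1\le\sum_{j\ge1}\sum_{k\ge j}2^{j-k+1}r_j\le12.\tag{8}$$

Finally,
$$x_k-x_{k-1}=x1_{I_k}+e_k-e_{k-1}+w_k-w_{k-1}.$$
Use $K_{2^k}\le|\cdot|_1$ and $K_{2^k}\le\sqrt2K_{2^{k-1}}$. By (7) and (8), the required sum is at most $1+24+2(1+\sqrt2)<30$. ∎

**Corollary 4.** *Let $W=(W_i)_{i\le n}$ have independent symmetric coordinates with log-concave tails and $|W_i|\le m_i<\infty$. Let $T\subset\mathbb R^n$ be finite and $M>0$. Suppose there are a decomposition $t=x(t)+y(t)$ and an admissible sequence such that, for all $t\in T$,*
$$\sum_im_i|x(t)_i|\le M,\qquad\sum_{k\ge0}\ \max_{s,s'\in B_k(t)}\|\langle y(s)-y(s'),W\rangle\|_{2^{k+1}}\le M.$$
*Then $\Gamma_W(T)\le LM$.*

*Proof.* Apply Proposition 3 to the map $t\mapsto(m_ix(t)_i/M)_i$. Put
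$$\pi_k(t)=\int s\,d\mu_{k,A_k(t)}(s)=x_k(t)+y_k(t)\in\operatorname{conv}T,$$
where $x_k$ and $y_k$ are the barycenters of $x$ and $y$. For large $k$ the cells are singletons, so $\pi_k(t)=t$.

By the contraction principle and (2), $\|\langle a,W\rangle\|_p\le K_p((m_ia_i)_i)$. Hence the increments of $x_k$ contribute at most $30M$ to the length. Both $y_k(t)$ and $y_{k-1}(t)$ lie in $\operatorname{conv}y(B_{k-1}(t))$, so the increments of $y_k$ contribute at most $M$.

The delayed sequence $\pi_{\max(k-7,0)}$ meets the cardinality requirement for a chain. By (M), the delay multiplies the length by at most a universal constant. ∎

With $W=\varepsilon$ and $m_i=1$, Corollary 4, (BL) and (2) give
$$\Gamma_\varepsilon(T)\le L\,S_\varepsilon(T).\tag{9}$$

**Lemma 5.** *Fix $C$. The property "$\Gamma_X(T)\le C\,S_X(T)$ for all finite $T$" is preserved by linear maps between finite-dimensional spaces. It is also preserved by convergence in all $L_p$, $p<\infty$.*

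*Proof.* Let $X=UW$ with $U$ linear. Then $S_X(T)=S_W(U^*T)$. Choose a map $\sigma:\operatorname{conv}U^*T\to\operatorname{conv}T$ with $U^*\sigma=\mathrm{id}$. Given a chain $(\pi'_k)$ for $U^*T$, take $k_1$ so large that $\pi'_{k_1}=\mathrm{id}$ and $2^{2^{k_1}}\ge|T|$. Put $\pi_k(t)=\sigma(\pi'_k(U^*t))$ for $k\le k_1$, and $\pi_k(t)=t$ afterwards. The last step lies in the kernel of $U^*$ and costs nothing. Thus $\Gamma_X(T)\le\Gamma_W(U^*T)$.

For limits, fix $k_*\ge1$ with $2^{2^{k_*}}\ge|T|$. Replacing $\pi_k$ by the identity for all $k\ge k_*$ does not increase the length of a chain, by the triangle inequality and monotonicity of $L_p$ norms. Hence
$$|\Gamma_X(T)-\Gamma_{X'}(T)|\le k_*\operatorname{diam}_2(T)\,\big\||X-X'|_2\big\|_{2^{k_*}}.$$
The quantity $S_X(T)$ is also continuous in $X$. ∎

By (9) and Lemma 5, Theorem B holds for all Rademacher series.

## 4. Log-concave tails

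We follow Hu, Wang and Wu [8] in reducing to truncated exponentials by a dyadic decomposition of slopes. Lemma 7 below is a dual form of their truncation principle. We give a different proof, which derives it from (BL) using log-concavity.

Let $1\le m_i<\infty$, $\eta_i=\xi_i\wedge m_i$, and $W=(\varepsilon_i\eta_i)_{i\le n}$.

**Lemma 6.** *Let $T$ be finite, let $w:T\to[0,\infty)^n$, and put $R=\mathbb E\max_t\langle w(t),\eta\rangle$. There are vectors $0\le a(t)\le w(t)$ such that*
$$\max_t\langle a(t),m\rangle\le eR,\qquad\mathbb E\max_t\langle w(t)-a(t),\xi\rangle\le eR.$$

*Proof.* Put $\ell_t(z)=\langle w(t)-a(t),z\rangle+\langle a(t),m\rangle$. Both terms are nonnegative for $z\ge0$. It therefore suffices to find $a$ with $\mathbb E\max_t\ell_t(\xi)\le eR$.

Fix $\beta>0$, and choose $a$ in the box $0\le a\le w$ to minimize
$$\Phi(a)=\beta^{-1}\,\mathbb E\log\sum_te^{\beta\ell_t(\xi)}.$$
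The functions $q_t=e^{\beta\ell_t}/\sum_se^{\beta\ell_s}$ are log-concave and sum to 1. Let $p_t=\mathbb Eq_t(\xi)>0$, and let $\nu_t$ have density $q_t/p_t$ with respect to the law of $\xi$. Then $\nu_t$ is a log-concave probability measure. Denote its mean by $b(t)$.

We have $\partial\Phi/\partial a(t)_i=p_t(m_i-b(t)_i)$. By minimality, $a(t)_i=0$ if $b(t)_i<m_i$, and $a(t)_i=w(t)_i$ if $b(t)_i>m_i$. Therefore
$$\int\ell_t\,d\nu_t=\sum_iw(t)_i\,(b(t)_i\wedge m_i).$$
The marginals of $\nu_t$ are log-concave, and a real log-concave variable is at least its mean with probability at least $1/e$ (Grünbaum's inequality; see [13, Lemma 5.4]). Thus $b(t)_i\wedge m_i\le e\int(z_i\wedge m_i)\,d\nu_t(z)$. Summing with weights $p_t$ gives
$$\mathbb E\sum_tq_t(\xi)\ell_t(\xi)\le e\,\mathbb E\sum_tq_t(\xi)\langle w(t),\eta\rangle\le eR.$$
Finally,
$$\max_t\ell_t\le\beta^{-1}\log\sum_te^{\beta\ell_t}=\sum_tq_t\ell_t-\beta^{-1}\sum_tq_t\log q_t\le\sum_tq_t\ell_t+\beta^{-1}\log|T|.$$
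Let $\beta\to\infty$ and take a limit point of the minimizers. ∎

**Lemma 7.** *Let $T\subset\mathbb R^n$ be finite and $S=S_W(T)$. There is a decomposition $t=x(t)+y(t)$ with $\sum_im_i|x(t)_i|\le LS$ for all $t$, and $S_{\mathcal E}(y)\le LS$.*

*Proof.* Since $\mathbb E\eta_i\ge1/2$, Jensen's inequality and the contraction principle give $S_\varepsilon(T)\le2S$. Take $x^0$, $y^0$ and $(\mathcal B_k)$ from (BL). Choose a representative $\rho_k(t)$ of each cell $B_k(t)$, and put
$$d_k(t)=y^0(\rho_k(t))-y^0(\rho_{k-1}(t)).$$
The map $d_k$ takes at most $2^{2^k}$ values, and $\sum_{k\ge1}2^{k/2}|d_k(t)|_2\le LS$.

Obtain $d'_k$ from $d_k$ by setting its $2^k$ largest coordinates in absolute value to zero (all of them if $n\le 2^k$). Then
$$|d_k-d_k'|_1\le2^{k/2}|d_k|_2,\qquad|d'_k|_\infty\le2^{-k/2}|d_k|_2.$$
Put $v(t)=y^0(\rho_0(t))+\sum_kd'_k(t)$ and $u(t)=t-v(t)$. The first bound gives $|u(t)|_1\le LS$. The second, with (2) and Lemma 1, gives $S_{\mathcal E}(v)\le LS$. By symmetry and contraction,
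$$S_W(u)\le S+S_W(v)\le S+S_{\mathcal E}(v)\le LS.$$

Next we use the Giné–Zinn argument. Symmetrize, and then remove the absolute values by the contraction principle for coordinatewise 1-Lipschitz maps [12, Theorem 4.12 and its proof]. Since $\mathbb E\eta_i\le1$, this gives
$$\mathbb E\max_t\langle|u(t)|,\eta\rangle\le\max_t|u(t)|_1+2S_W(|u|)\le\max_t|u(t)|_1+2S_W(u)\le LS.$$

Apply Lemma 6 to $w=|u|$. Set $x(t)_i=\operatorname{sgn}(u(t)_i)\,a(t)_i$ and $y=v+(u-x)$. The bound on $x$ follows. Also
$$S_{\mathcal E}(y)\le S_{\mathcal E}(v)+\mathbb E\max_t\langle w(t)-a(t),\xi\rangle\le LS.\qquad∎$$

Apply (T) to the map $y$ of Lemma 7. Since $\|\langle a,W\rangle\|_p\le\|\langle a,\mathcal E\rangle\|_p$, the bounds (2) and Corollary 4 give
$$\Gamma_W(T)\le L\,S_W(T),\tag{10}$$
uniformly in the truncation levels.

**Lemma 8.** *Let $\zeta\ne0$ be symmetric with log-concave tails. There are $c>0$ and $m_j\in[1,\infty]$ such that*
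$$\zeta'=c\sum_{j\ge0}2^{-j}\varepsilon_j(\xi_j\wedge m_j)$$
*satisfies $\zeta\le_{cx}L\zeta'$ and $\zeta'\le_{cx}L\zeta$.*

*Proof.* The variable $|\zeta|$ has the law of $h(\xi_0)$, where
$$h(s)=\sup\{t\ge0:-\log\mathbb P(|\zeta|\ge t)\le s\}$$
is nonnegative, nondecreasing and concave. Rescale so that $h(1)=1$, and take $c=1$. For $p\ge1$ we have $h(s)\le h(p)(1+s/p)$, $\|\xi_0\|_p\le p$ and $\mathbb P(\xi_0\ge p)=e^{-p}$. Hence
$$h(p)/e\le\|\zeta\|_p\le2h(p).$$

Let $g(s)=s$ on $[0,1]$ and $g(s)=h(s)$ on $[1,\infty)$. This function is concave, with $0\le g'\le1$. Let $m_j\ge1$ be the length of the interval $\{g'\ge2^{-j}\}$. Comparing derivatives gives $\sum_j2^{-j}(s\wedge m_j)\le2g(s)$. By Minkowski's inequality,
$$\|\zeta'\|_p\le\sum_j2^{-j}(p\wedge m_j)\le2h(p).$$

For the reverse bound, put $s_j=(p\wedge m_j)-(p\wedge m_{j-1})$, where $m_{-1}=0$. Then $s_j\le m_j$, $\sum s_j\le p$, and $h(p)=\int_0^pg'\le2\sum_j2^{-j}s_j$. Since $\sum_{j>p}2^{-j}s_j\le p2^{-p}\le1\le s_0$, we get
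$$h(p)\le4\sum_{j\le p}2^{-j}s_j.$$
The event that $\varepsilon_j=1$ and $\xi_j\ge s_j$ for all $j\le p$ has probability at least $(4e)^{-p}$. Discarding the terms with $j>p$ by Jensen's inequality, we obtain $\|\zeta'\|_p\ge h(p)/(16e)$.

Both variables thus have $L_p$ norms comparable to $h(p)$, and $h(2p)\le2h(p)$. Apply Lemma 2 in both directions. ∎

**Proof of Theorems B and C(a).** First let $X=\sum_{i\le n}\zeta_iu_i$ be a finite sum. Put $X'=\sum_{i\le n}\zeta_i'u_i$, with independent $\zeta'_i$ from Lemma 8. The vector $X'$ is a limit in every $L_p$ of linear images of vectors $W$ as in (10). By Lemma 5, $\Gamma_{X'}(T)\le LS_{X'}(T)$.

Convex order is preserved by independent sums, so $X\le_{cx}LX'$ and $X'\le_{cx}LX$. Therefore
$$\Gamma_X(T)\le L\,\Gamma_{X'}(T)\le L\,S_{X'}(T)\le L\,S_X(T).$$
Infinite series follow from (M) and Lemma 5. The remaining claims follow from (3). ∎

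## 5. Proof of Theorem A

**Step 1: expected norms.** Take $\varphi_1,\dots,\varphi_d$ in the unit ball of $F^*$. The vector $(\varphi_j(X))_{j\le d}$ belongs to $\mathcal L$. With respect to this vector, the process $Z_t=\sum_jt_j\varphi_j(Y)$ satisfies (1) on all of $\mathbb R^d$. Theorem C(a), with $T=\{0,\pm e_1,\dots,\pm e_d\}$, gives
$$\mathbb E\max_j|\varphi_j(Y)|\le L\,\mathbb E\max_j|\varphi_j(X)|.$$
Passing to the limit along a norming sequence, we obtain
$$\mathbb E\|Y\|\le L\,\mathbb E\|X\|.\tag{11}$$

**Step 2: convex order.** We use a variant of the replication argument of van Handel [6], which builds on an idea of J. Liu.

Put $\bar Y=Y-\mathbb EY$. By the hypothesis and (M), $\|\varphi(\bar Y)\|_p\le L\|\varphi(X)\|_p$ for all $p\ge1$. Lemma 2 gives a universal $L_1$ such that
$$\varphi(\bar Y)\le_{cx}L_1\varphi(X)\qquad(\varphi\in F^*).\tag{12}$$

A continuous convex function on a separable Banach space is an increasing limit of finite maxima of continuous affine functions. By monotone convergence, we may assume that $F=\mathbb R^d$ and
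$$f(z)=\max_{t\in T}\big(\langle t,z\rangle-c_t\big)$$
with $T$ finite.

Let $\mathbf X=(X_1,\dots,X_N)$ and $\mathbf Y=(Y_1,\dots,Y_N)$ consist of independent copies of $X$ and $\bar Y$, respectively. Then $\mathbf X\in\mathcal L$. By (12) and independence,
$$\sum_j\langle t_j,Y_j\rangle\le_{cx}L_1\sum_j\langle t_j,X_j\rangle\qquad(t_1,\dots,t_N\in\mathbb R^d).$$
In particular, the $L_p$ norms of these sums compare with constant $L_1$. Theorem C(a) gives a universal $L_2$ such that
$$S_{\mathbf Y}(T')\le L_2S_{\mathbf X}(T')\quad\text{for every finite }T'\subset(\mathbb R^d)^N.\tag{13}$$

Let $\tau(z)\in T$ be a measurable choice of maximizer in the definition of $f(z)$. Put $\bar c=\mathbb Ec_{\tau(\bar Y)}$. For $\delta>0$, consider the nonempty set
$$T_N=\Big\{(t_1,\dots,t_N)\in T^N:\sum_jc_{t_j}\le N(\bar c+\delta)\Big\}.$$
Since $\langle t_j,L_2X_j\rangle\le f(L_2X_j)+c_{t_j}$,
$$N^{-1}L_2S_{\mathbf X}(T_N)\le\mathbb Ef(L_2X)+\bar c+\delta.$$

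By the law of large numbers, $(\tau(Y_j))_{j\le N}\in T_N$ with probability tending to 1. All averages $N^{-1}\sum_j\langle t_j,Y_j\rangle$ with $t_j\in T$ are bounded in absolute value by $\max_{t\in T}|t|_2\cdot N^{-1}\sum_j|Y_j|_2$. This variable is bounded in $L_2$ uniformly in $N$, so the exceptional event contributes $o(1)$. Hence
$$\liminf_NN^{-1}S_{\mathbf Y}(T_N)\ge\mathbb E\langle\tau(\bar Y),\bar Y\rangle=\mathbb Ef(\bar Y)+\bar c.$$
Apply (13) to $T_N$ and let $\delta\to0$. This gives $\mathbb Ef(\bar Y)\le\mathbb Ef(L_2X)$.

**Step 3: moments and tails.** Step 2 with $f=\|\cdot\|^p$, together with (11), gives the comparison of all moments. Lemma 2 and (M), applied to $\|Y\|/L$ and $\|X\|$, give the comparison of tails. ∎

## 6. Nonconvex index sets: proof of Theorem C(b)

**Upper bound.** Let $|T|\le2^{2^r}$. Take $x$, $y$ and $(\mathcal B_k)$ from (BL), and choose a representative $\rho_k(t)$ of each cell $B_k(t)$. Then $\rho_k(t)=t$ for $k\ge r$.

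Put $s=\lceil\log_2r\rceil$ and $\pi_k=\rho_{s\lfloor k/s\rfloor}$. This chain stays in $T$. It moves only at the levels $k=js$ with $1\le j\le\lceil r/s\rceil$. By (2), the cost at such a level is at most
$$2\max_{t'\in T}|x(t')|_1+2^{s/2}\,2^{(j-1)s/2}\operatorname{diam}_2y(B_{(j-1)s}(t)).$$
The length is therefore at most
$$L(r/s+2^{s/2})\,S_\varepsilon(T)\le L\frac r{\log r}\,S_\varepsilon(T).$$
Lemma 1 gives the upper bound.

**Lower bound.** Put $h=r-1$ and $\Sigma=\prod_{k=1}^h\{-1,1\}^{2^k}$, so that $|\Sigma|\le2^{2^r}$. Write $\sigma=(\sigma_1,\dots,\sigma_h)$ for its elements and $\sigma|k=(\sigma_1,\dots,\sigma_k)$ for their prefixes.

For each $\sigma$, take a coordinate unit vector $e_\sigma$. For each nonempty prefix $v$, take a vector $g_v$ with $2^h$ nonzero coordinates, all equal to $2^{-h/2}$. Choose all these vectors with pairwise disjoint supports. Define
$$t(\sigma)=e_\sigma+\frac1h\sum_{k=1}^h2^{-k/2}g_{\sigma|k},\qquad\psi(\sigma)=(2^{-k}\sigma_k)_{k=1}^h,\qquad T=t(\Sigma).$$

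Matching $\sigma$ to the random signs gives $S_\varepsilon(\psi)=h$. On the other hand, there are at most $2^{2^{k+1}}$ prefixes of length $k$, and $|g_v|_2=1$. The subgaussian maximal inequality gives $\mathbb E\max_\sigma\langle g_{\sigma|k},\varepsilon\rangle\le2\cdot2^{k/2}$. Hence $S_\varepsilon(T)\le3$.

It remains to compare increments. Let $\sigma\ne\sigma'$ first differ in block $j$, and let $p\ge2$. Put
$$q=\min(p,2^h),\qquad l=\max(0,\log_2q-j),\qquad\theta=2^{l/2}/h.$$
Applying (2) to each block gives
$$\|\langle\psi(\sigma)-\psi(\sigma'),\varepsilon\rangle\|_p\le2\sum_{k=j}^h\min\big(1,\sqrt{p2^{-k}}\big)\le2(l+5).$$

By Jensen's inequality, deleting coordinates does not increase the $L_p$ norm of a Rademacher sum. In $t(\sigma)-t(\sigma')$, keep either the support of $e_\sigma$ or that of $g_{\sigma|j}$. Since $K_p(g_v)=\sqrt q$, (2) gives
$$\|\langle t(\sigma)-t(\sigma'),\varepsilon\rangle\|_p\ge\max\Big(1,\frac{2^{-j/2}\sqrt q}{Lh}\Big)\ge\frac{\max(1,\theta)}L.$$

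Now $l=2\log_2h+2\log_2\theta$, so $2(l+5)\le L\log(2h)\max(1,\theta)$. Thus, for a suitable universal $L_3$, the Bernoulli process
$$Z_{t(\sigma)}=\frac{\langle\psi(\sigma),\varepsilon\rangle}{L_3\log(2h)}$$
satisfies (1) on $T$. Yet
$$\mathbb E\max_{t\in T}Z_t=\frac h{L_3\log(2h)}\ge\frac r{L\log r}\,S_\varepsilon(T).\qquad∎$$

## References

1. S. V. Astashkin, *Selection of subsystems of random variables equivalent in distribution to the Rademacher system*, arXiv preprint, August 2000.
2. W. Bednorz, *Some remarks on the Oleszkiewicz problem*, arXiv:1603.07900.
3. W. Bednorz, R. Latała, *On the boundedness of Bernoulli processes*, Ann. of Math. 180 (2014), 1167–1203.
4. W. Bednorz, R. Martynek, *On a contraction property of Bernoulli canonical processes*, arXiv:1812.04399.
5. W. Bednorz, R. Martynek, R. Meller, *An invariant variational proof for canonical processes with independent symmetric log-concave tails*, arXiv:2609.19982.
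6. R. van Handel, *On the subgaussian comparison theorem*, arXiv:2512.18588.
7. P. Hitczenko, *Domination inequality for martingale transforms of a Rademacher sequence*, Israel J. Math. 84 (1993), 161–178.
8. X. Hu, H. Wang, X. Wu, *Majorizing measures for canonical processes with log-concave tails*, arXiv:2609.13959.
9. R. Latała, *Tail and moment estimates for sums of independent random vectors with logarithmically concave tails*, Studia Math. 118 (1996), 301–304.
10. R. Latała, *On weak tail domination of random vectors*, Bull. Pol. Acad. Sci. Math. 57 (2009), 75–80; arXiv:0711.1477.
11. R. Latała, T. Tkocz, *A note on suprema of canonical processes based on random variables with regular moments*, Electron. J. Probab. 20 (2015); arXiv:1406.6584.
12. M. Ledoux, M. Talagrand, *Probability in Banach Spaces*, Springer, 1991.
13. L. Lovász, S. Vempala, *The geometry of logconcave functions and sampling algorithms*, Random Structures Algorithms 30 (2007), 307–358.
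14. M. Talagrand, *Regularity of Gaussian processes*, Acta Math. 159 (1987), 99–149.
15. M. Talagrand, *The supremum of some canonical processes*, Amer. J. Math. 116 (1994), 283–325.
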